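\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title{Ancient solutions of Gauss curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we classify the complete, strictly convex ancient solutions of the Gauss curvature flow in all dimensions. Apart from shrinking spheres, they are the translating solitons and the ovals that fill a cylinder with bounded cross-section. Solutions lying in such a cylinder were previously classified by Choi, Choi and Daskalopoulos; here no assumption is made at infinity. We also show that the same alternative holds for the flow by $K^\alpha$ whenever $\alpha>1/2$, and that only spheres remain when $\alpha>1$.
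\end{abstract}

\maketitle

\baselineskip=15pt
\parskip=3pt

\section{Introduction}

Let $M_t=\partial Q_t$ be a smooth family of complete convex hypersurfaces in $\R^{n+1}$, $n\geq2$, with positive Gauss curvature $K$. Given $\alpha>0$, we call $M_t$ a \emph{solution} of the $\alpha$-Gauss curvature flow if it moves into the closed convex set $Q_t$ with normal speed $K^\alpha$. The positivity of $K$ is part of this definition. A solution is \emph{ancient} if it is defined on a time interval $(-\infty,T)$. In terms of the support function $H$ (see \S2), the flow is the parabolic Monge-Amp\`ere equation
\begin{equation}\label{flow}
(-H_t)^{1/\alpha}\det\,(\nabla_{ij}H+H\delta_{ij})=1 .
\end{equation}

The forward behaviour of compact solutions is well understood: for $\alpha>1/(n+2)$ they shrink to round points \cite{A99,AGN,BCD,Ch85,GN,Ts}. The backward problem is then: What are all the ancient solutions?

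For curves and $\alpha=1$ the answer was given by Daskalopoulos-Hamilton-\v{S}e\v{s}um \cite{DHS} and Bourni-Langford-Tinaglia \cite{BLT}. A central ingredient of \cite{BLT} is the theorem of Wang \cite{W} that a convex ancient solution of the curve shortening flow is a circle or lies in a strip. Other powers of the curvature were treated in \cite{BCN}.

When $n\geq2$, the results known to us require a hypothesis at infinity. Compact solutions with bounded eccentricity are spheres, see Risa-Sinestrari \cite{RS}. For $\alpha>1/2$, Urbas \cite{U} constructed a translating soliton in each \emph{cylinder}, by which we mean a set congruent to $\omega\times\R$ with $\omega\subset\R^n$ bounded, open and convex. For $\alpha=1$, Choi, Choi and Daskalopoulos \cite{CCD} constructed compact ancient ovals, which look like two such solitons glued together. They proved that the soliton and the oval are the only ancient solutions asymptotic to a given cylinder. This leaves out all solutions that do not lie in a cylinder. For the mean curvature flow there are many of these, for instance in slabs or sweeping out the whole space \cite{W}. We show that for the Gauss curvature flow the sphere is the only one.

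We say that an ancient solution \emph{fills} the set $\bigcup_t Q_t$.

\textbf{When $\alpha=1$}, we obtain the following classification.

\begin{theorem}\label{T1}
Every ancient solution of the Gauss curvature flow in $\R^{n+1}$ is one of the following:
\begin{itemize}
\item[(I)] a family of shrinking spheres;
\item[(II)] a translating soliton that fills a cylinder;
\item[(III)] a compact solution that fills a cylinder.
\end{itemize}
Up to isometries and translations in time, a given cylinder is filled by at most one solution of type (II) and at most one of type (III).
\end{theorem}

The main assertion is that the list is exhaustive. The uniqueness statement is essentially that of \cite{CCD}; we include a short proof which needs no regularity of $\partial\omega$. We remark that for some cross-sections the soliton has flat sides \cite{CDL}. We do not study such generalised solutions, nor do we determine which cross-sections give solutions with $K>0$.

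\textbf{When $\alpha\neq1$}, the answer depends on the side of $1$ on which $\alpha$ lies.

\begin{theorem}\label{T2}
If $1/2<\alpha<1$, every ancient solution of the $\alpha$-Gauss curvature flow is of type (I), (II) or (III). If $\alpha>1$, every ancient solution is of type (I).
\end{theorem}

The bound $\alpha>1/2$ is sharp, since for $\alpha\leq1/2$ the rotationally symmetric soliton is an entire graph \cite{U}. For $\alpha<1$ we do not prove the uniqueness of solutions of type (III).

Some of our tools have counterparts in the work of Huang and Liu \cite{HL} on noncompact $L_p$-Minkowski problems, which builds on Chou-Wang \cite{CW} and includes homothetic solutions of \eqref{flow}. They restrict the homogeneous extension of $H$ to a hyperplane. They then rule out hypersurfaces by integrating the equation over the spherical image, and control solutions by barriers built from the distance to its boundary. We use similar devices for time-dependent solutions, with a great subsphere of $\Sn$ in place of the boundary.

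A compact solution has, as $t\to-\infty$, some number $m$ of long directions. If $m\leq n$, a first barrier shows that its width in the other directions stays bounded. A second barrier, made of powers of the distance to the great subsphere, shows that if $m\alpha>1$ then the solution touches the boundary of the region it fills. This is a backward version of the persistence of flat sides \cite{A00,Ha}, and it contradicts $K>0$. To apply the barriers one has to know that the solution grows in all of its long directions. We prove this by combining the Aleksandrov reflection \cite{CG} with a weighted form of Caffarelli's localisation theorem \cite{Ca1,JS}.

The paper is arranged as follows. In \S2 we collect the formulas and known results that we need, and prove two general lemmas. In \S3 we treat noncompact solutions. In \S4 we treat compact solutions: they are shown to be of type (I) or (III) in \S4.1--\S4.4, and the uniqueness for $\alpha=1$ is proved in \S4.5.

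\section{Preliminaries}

From now on $\alpha>1/2$. We write $\sigma$ for the spherical measure, $|\cdot|$ for volume, and $A\approx B$ if $A/B$ lies between two positive constants. For a closed convex set $Q$ we denote by $h_Q$ its support function, by $S_Q$ its surface area measure and by $\rec Q$ its recession cone, see \cite{Ro,S}.

\subsection{Support function}
Let $H(\cdot,t)=h_{Q_t}$. The Gauss map is a diffeomorphism from $M_t$ onto an open set $D\subset\Sn$, which is the interior of the polar cone of $\rec Q_t$ intersected with $\Sn$. Let $X(\xi,t)$ be its inverse. With $\W[H]=\nabla^2H+HI$ we have $\det\W[H]=1/K$ and $H_t=-K^\alpha$, which gives \eqref{flow}.

Extend $H$ to be homogeneous of degree one. For a unit vector $\xi_0$, put $v(y,t)=H(y+\xi_0,t)$, $y\perp\xi_0$. Then $Dv$ is the projection of $X$ along $\xi_0$, and the computation in \cite[\S2.2]{HL} turns \eqref{flow} into
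\begin{equation}\label{chart}
(-v_t)^{1/\alpha}\det D^2v=(1+|y|^2)^{-(n+2-1/\alpha)/2}\leq1 .
\end{equation}
If $M_t$ is a solution, so is $\mu M_{t/\mu^{1+n\alpha}}$ for $\mu>0$. We use freely the avoidance principle for two solutions of which one is compact. We also use the following results.

\begin{itemize}
\item[(F1)] Every smooth closed convex hypersurface with $K>0$ generates a unique solution, which shrinks to a point in finite time \cite{Ch85,Ts}. After rescaling about this point it converges to a sphere centred there \cite{AGN,BCD,GN}.
\item[(F2)] For a compact ancient solution, $H$ is concave in $t$. This is the Harnack inequality of \cite{Ch91} with initial time $-\infty$.
\item[(F3)] If $L$ is a convex body with $h_L>0$ and $dS_L=c\,h_L^{-1/\alpha}d\sigma$, then $L$ is a ball centred at the origin. Indeed $L$ is smooth with positive curvature by \cite{Ca1,Ca2}, and \cite{BCD} applies.
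\item[(F4)] Given two absolutely continuous finite measures on $\R^n$, a gradient of a convex function pushing the first onto the second is unique almost everywhere \cite{Mc}.
\item[(F5)] If $P$ is closed and convex, $\pi$ is linear and $\rec P\cap\ker\pi=\{0\}$, then $\pi P$ is closed and $\rec\pi P=\pi\rec P$ \cite[Theorem 9.1]{Ro}.
\end{itemize}

Finally, let $\mathcal C\neq\{0\}$ be a closed convex cone containing no line. Then
\begin{equation}\label{cone}
\text{some unit vector $e$ in the relative interior of $\mathcal C$ has $x\cdot e>0$ on $\mathcal C\setminus\{0\}$.}
\end{equation}
Otherwise, in the span of $\mathcal C$, some $w\neq0$ would separate $\mathcal C$ from its dual cone $\mathcal C^*$. Then $w\in\mathcal C^*$ and $w\cdot y\leq0$ for all $y\in\mathcal C^*$, which is absurd.

\subsection{Two lemmas}

\begin{lemma}[Lifespan]\label{life}
A compact solution with initial volume $V$ and initial diameter $d$ exists for a time $T\geq c(n,\alpha)V^\alpha d^{1-\alpha}$.
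\end{lemma}

\begin{proof}
Let $\alpha\leq1$, and let $e$ be the direction of a diameter of the initial body. The projection of $Q_t$ along $e$ has measure at most $(n+1)V/d$. Since $1-1/\alpha>-1$, H\"older's inequality gives
\[
-\frac{d}{dt}|Q_t|=\int K^\alpha dS_{Q_t}\leq\Big(\int|\xi\cdot e|^{1-1/\alpha}d\sigma\Big)^{\alpha}\Big(\int|\xi\cdot e|\,dS_{Q_t}\Big)^{1-\alpha}\leq C\Big(\frac Vd\Big)^{1-\alpha}.
\]
Integrating over $(0,T)$ proves the claim. If $\alpha>1$, then
\[
V=\iint|H_t|^{1-1/\alpha}d\sigma dt\leq CT^{1/\alpha}\Big(\iint|H_t|\,d\sigma dt\Big)^{1-1/\alpha}\leq CT^{1/\alpha}d^{1-1/\alpha}. \qedhere
\]
\end{proof}

The next lemma is a version of Caffarelli's localisation theorem \cite{Ca1} with a weight on the gradient; compare \cite{JS}.

\begin{lemma}[Strict convexity]\label{strict}
Let $v:\R^k\to\R$ be convex. Let $g\geq0$ be a function on a convex set containing $\partial v(\R^k)$, such that $g^{1/N}$ is concave for some $N\geq1$. Suppose that
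\begin{equation}\label{wMA}
\int_{\partial v(B)}g\approx|B|
\end{equation}
for the Borel subsets $B$ of each bounded set, with constants depending on that set. Then $v$ is strictly convex.
\end{lemma}

\begin{proof}
Suppose not. After subtracting an affine function, $v\geq0$ and $\Sigma=\{v=0\}$ has more than one point. As $\partial v(\R^k)$ has positive measure, $\Sigma$ contains no line, so it has an exposed point. We may assume that $\Sigma\cap\{y_1\geq0\}=\{0\}$, and that $\Sigma$ meets $\{y_1=-\delta\}$ for some $\delta>0$. The set $\Sigma\cap\{y_1\geq-\delta\}$ is compact.

Let $v_\eps=v-\eps(y_1+\delta)$ and $U_\eps=\{v_\eps<0\}$. As $\eps\to0$, the sets $U_\eps$ are eventually bounded and converge to $\Sigma\cap\{y_1\geq-\delta\}$. Hence $\delta_\eps=\sup_{U_\eps}y_1\to0$, while $\inf_{U_\eps}y_1=-\delta$. Also $v_\eps(0)=-\eps\delta$ and $v_\eps\geq-\eps(\delta+\delta_\eps)$.

By John's lemma, an affine change of variables turns $U_\eps$ into a set $U$ with $B_1\subset U\subset B_k$, and $v_\eps/(\eps\delta)$ into a convex function $w\geq-2$ vanishing on $\partial U$. We have $w(y_0)=-1$ at a point $y_0$ whose distance from a supporting hyperplane of $U$ is $\eta\leq2k\delta_\eps/\delta$. Comparison with the cone of vertex $(y_0,-1)$ shows that $\partial w(U)$ contains the interior $\Gamma$ of the convex hull of $B_{1/2k}$ and a point of norm $1/\eta$. On the other hand, $\partial w(B_{1/2})\subset\overline B_4$.

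Let $\tilde g$ be $g$ in the new gradient variable. By concavity, $\tilde g\geq2^{-N}\tilde g(0)$ on $\frac12\Gamma$, and $\tilde g\leq C\tilde g(0)$ on $\partial w(B_{1/2})$. Therefore, by \eqref{wMA},
\[
\frac c\eta\,\tilde g(0)\leq\int_{\partial w(U)}\tilde g\leq C\int_{\partial w(B_{1/2})}\tilde g\leq C'\tilde g(0).
\]
The integrals are positive, so $\tilde g(0)>0$. This is impossible as $\eta\to0$.
\end{proof}

\section{The case of noncompact solutions}

In this section $Q_t$, $t<T$, is an ancient solution which is noncompact at some time, and hence at all earlier times. We show that it is of type (II). We begin with an integration argument as in \cite{HL}.

\begin{lemma}[Nonexistence]\label{non}
If $\alpha>1$, there is no noncompact translating solution.
\end{lemma}

\begin{proof}
If the velocity is $\lambda e$ with $|e|=1$, then $K^\alpha=\lambda|\xi\cdot e|$. The area of $M_t$ is
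\[
\int_DK^{-1}d\sigma\leq\lambda^{-1/\alpha}\int_{\Sn}|\xi\cdot e|^{-1/\alpha}d\sigma<\infty .
\]
But a complete noncompact convex hypersurface has infinite area.
\end{proof}

\subsection{Comparison}

\begin{lemma}\label{shift}
Let $t_1<t_2<T$, $r>0$, and let $e\in\rec Q_{t_1}$ be a unit vector. There is $\ell>0$ such that $x+\ell e\in Q_{t_2}$ whenever $B_r(x)\subset Q_{t_1}$.
\end{lemma}

\begin{proof}
The ellipsoid centred at $x+\ell e$, with semi-axis $\ell\geq r$ along $e$ and all other semi-axes $r/2$, lies inside $Q_{t_1}$. By Lemma \ref{life} its flow exists for a time at least $cr^{n\alpha}\ell$, and by symmetry it contains its centre throughout. Take $\ell$ large and use the avoidance principle.
\end{proof}

It follows that $\rec Q_t$, and hence $D$, is independent of $t$. Choose $e$ for this cone as in \eqref{cone}, and take $e=e_{n+1}$. Then $-e\in D$, the sets $Q_t\cap\{x_{n+1}\leq c\}$ are compact, and $\xi\cdot e<0$ on the open set $D$. Thus $M_t$ is a graph over a convex domain $\omega\subset\R^n$. By Lemma \ref{shift}, $\omega$ is also independent of $t$.

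The next lemma replaces (F2). The link between Harnack inequalities and concavity is well known, see \cite{BL}.

\begin{lemma}\label{mink}
Suppose $T>0$. Let $Q'_t$, $t\geq0$, be either $Q_t$ itself or a compact solution with $Q'_0\subset Q_0$. Let $0<s<1$, $t',t''>0$ and $t=(t')^{1-s}(t'')^s$. Then
\begin{equation}\label{minc}
(1-s)Q_{t'}+sQ'_{t''}\subset Q_t ,
\end{equation}
provided that the three sets are defined.
\end{lemma}

\begin{proof}
Put $a=t'/t$, $b=t''/t$ and $P_\rho=(1-s)Q_{a\rho}+sQ'_{b\rho}$ for $0\leq\rho\leq t$. This is a smooth family with positive curvature $K_P$ and spherical image $D$, and $P_0\subset Q_0$. Since $a^{1-s}b^s=1$ and $\log\det$ is concave, its inward speed is
\[
(1-s)aK^\alpha+sb(K')^\alpha\geq\big(K^{1-s}(K')^s\big)^\alpha\geq K_P^\alpha .
\]
We must show that $P_\rho\subset Q_\rho$. Contracting $P_\rho$ slightly towards an interior point of $Q_0$ and rescaling time, we may assume $P_0+B_r\subset Q_0$ for some $r>0$. By Lemma \ref{shift} there is $\ell$ with $P_0+\ell e\subset Q_t$. We may also assume $x_{n+1}\geq0$ on $Q_0$.

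Let $\Lambda x=x+\eps x_{n+1}e$. This map changes speeds and Gauss curvatures by factors $1+O(\eps)$. Hence, for a suitable $C$, the family $\Lambda P_{(1+C\eps)\rho}$ moves inward with speed strictly greater than the $\alpha$-th power of its curvature. It starts in the interior of $Q_0$. If $x\in P_0$ and $\eps x_{n+1}>\ell$, then $\Lambda x\in\inter Q_t$. So contact with $M_\rho$ can only take place in a fixed compact set, and there the maximum principle excludes a first contact. Letting $\eps\to0$ completes the proof.
\end{proof}

Apply \eqref{minc} with $Q'=Q$ and $s=1/2$, measuring time from $t_1$, and let $t_1\to-\infty$. The geometric mean becomes the arithmetic mean, so $H$ is concave in $t$. That is,
\begin{equation}\label{mono}
K(\xi,t)\ \text{ is nondecreasing in $t$, for each }\xi\in D.
\end{equation}

\subsection{Classification}

\begin{theorem}\label{Tnc}
A noncompact ancient solution is of type (II), and it exists only if $\alpha\leq1$. It is determined by its cylinder up to isometries and translations in time.
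\end{theorem}

\begin{proof}
We first show that $\omega$ is bounded. Fix $t_0<T$ and an ellipsoid $\omega'\Subset\omega$. Then $\omega'\times[h_0,\infty)\subset Q_{t_0}$ for some $h_0$. Let $\Theta$ be large, and measure time from $t_0-\Theta$. Let $Q'$ be the solution starting from the ellipsoid with central section $\omega'\times\{h_0+\ell\}$ and vertical semi-axis $\ell=C|\omega'|^{-\alpha}\Theta$. By Lemma \ref{life}, for a suitable $C=C(n,\alpha)$ it still exists at time $2\Theta$, and it contains its centre.

Use \eqref{minc} with $t=\Theta$, $t''=2\Theta$ and $t'=2^{-s/(1-s)}\Theta$. Evaluate the support functions at $-e$ and differentiate at $s=0$. In the original time variable this gives
\[
\Theta\,(\log2)\,K^\alpha(-e,t_0)\leq H(-e,t_0)+h_0+\ell .
\]
Letting $\Theta\to\infty$ we get $K(-e,t_0)\leq C/|\omega'|$. So the volumes of the ellipsoids in $\omega$ are bounded, and $\omega$ is bounded.

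Consequently $D$ is the open lower hemisphere, and
\[
\int_D|\xi\cdot e|\,K^{-1}(\xi,t)\,d\sigma=|\omega|<\infty\qquad\text{for all }t .
\]
By \eqref{mono}, $K(\xi,t)$ is independent of $t$. Thus, with $\xi_0=-e$ in \eqref{chart}, we have $v(y,t)=v(y,t_0)-(t-t_0)\psi(y)$. Since $Dv\in\omega$ for all $t$, the function $\psi$ is a constant $\lambda>0$. Hence the solution translates and fills $\omega\times\R$, and $\alpha\leq1$ by Lemma \ref{non}.

By \eqref{chart}, the gradient of the graph function pushes the Lebesgue measure on $\omega$ onto $\lambda^{-1/\alpha}(1+|y|^2)^{-(n+2-1/\alpha)/2}dy$. The total mass determines $\lambda$, and (F4) determines the function up to a constant.
\end{proof}

\section{The case of compact solutions}

Let the solution be compact. By (F1) we may assume that it shrinks to the origin at $t=0$. Throughout this section we use the backward time $\tau=-t>0$, and write $Q_\tau$ and $H(\xi,\tau)$. Then $dS_{Q_\tau}=H_\tau^{-1/\alpha}d\sigma$, and by (F2)
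\begin{equation}\label{conc}
0<H_\tau\leq H/\tau,\qquad Q_\tau\subset Q_{s\tau}\subset sQ_\tau\quad(s\geq1).
\end{equation}
For $1\leq i\leq n+2$ define the widths
\[
a_i(\tau)=\min_{\dim E=i-1}\ \max_{x\in Q_\tau}\dist(x,E),
\]
where $E$ runs over linear subspaces. Thus $a_1=\max_{Q_\tau}|x|$ and $a_{n+2}=0$. We have
\begin{equation}\label{vol}
|Q_\tau|\,a_1(\tau)^{1/\alpha-1}\approx\tau^{1/\alpha}.
\end{equation}
The upper bound is Lemma \ref{life}. For the lower bound, \eqref{conc} gives $(n+1)|Q_\tau|=\int H\,dS_{Q_\tau}\geq\tau^{1/\alpha}\int H^{1-1/\alpha}d\sigma$, and $a_1/2\leq H\leq a_1$ on a cap of fixed size.

Let $m\in\{1,\dots,n+1\}$ be the least index with $\liminf_{\tau\to\infty}a_{m+1}/a_1=0$. Then
\begin{equation}\label{round}
a_m(\tau)\geq c_0\,a_1(\tau)\qquad(\tau\geq1)
\end{equation}
for some $c_0>0$. We shall prove the following result.

\begin{theorem}\label{Tc}
Either $m=n+1$ and the solution is of type (I), or $m=1$, $\alpha\leq1$ and the solution is of type (III).
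\end{theorem}

\subsection{Blow-down}
Call a sequence $\tau_j\to\infty$ \emph{admissible} if $a_{m+1}(\tau_j)/a_1(\tau_j)\to0$. Let $\mathcal L$ be the set of all Hausdorff limits of $Q_{\tau_j}/a_1(\tau_j)$ along admissible sequences. It is compact, by a diagonal argument. By \eqref{round}, each $L\in\mathcal L$ is an $m$-dimensional convex set with $0\in L$ and $\Hm^m(L)\approx1$.

Fix an admissible sequence. The smallest origin-symmetric ellipsoid containing $Q_{\tau_j}$ has semi-axes $b_i\approx a_i(\tau_j)$, $1\leq i\leq n+1$, with dimensional constants. Let $A_j$ be the symmetric matrix with the same principal directions, whose first $m$ eigenvalues equal $a_1(\tau_j)$ and whose other eigenvalues are $b_{m+1},\dots,b_{n+1}$. The bodies $A_j^{-1}Q_{\tau_j}$ lie in a fixed ball and have volume $\approx1$. By \eqref{conc}, after passing to a subsequence,
\[
\hat A_j:=A_j/a_1(\tau_j)\to\pi,\qquad A_j^{-1}Q_{s\tau_j}\to P_s\quad\text{for all }s>0 .
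\]
Here $\pi$ is the orthogonal projection onto an $m$-dimensional subspace $E$, and each $P_s$ is a convex body with nonempty interior. We call this a \emph{blow-down}. Put
\[
P_\infty=\overline{\textstyle\bigcup_sP_s},\qquad L_s=\pi P_s,\qquad L_\infty=\pi P_\infty,\qquad \ell(s)=\max_{L_s}|x| .
\]
Then $Q_{s\tau_j}/a_1(\tau_j)\to L_s$. The sequence $s\tau_j$ is again admissible, so $L_s/\ell(s)\in\mathcal L$. By \eqref{vol},
\begin{equation}\label{vol2}
|P_s|\,\ell(s)^{1/\alpha-1}\approx s^{1/\alpha},
\end{equation}
with constants independent of $s$ and of the blow-down.

\begin{lemma}\label{blow}
Every blow-down has the following properties.
\begin{itemize}
\item[(a)] On each compact subset of the open set $G_s=\{\xi\in\Sn: h_{P_s}(\xi)<h_{P_\infty}(\xi)\}$, the measure $S_{P_s}$ is comparable to the restriction of $\Hm^{m-1}$ to $\Sn\cap E$.
\item[(b)] $P_s=P_\infty\cap\pi^{-1}(L_s)$. Moreover $\rec P_\infty\cap\ker\pi=\{0\}$, $L_\infty$ is closed, and $\rec L_\infty=\pi\rec P_\infty$.
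\item[(c)] $\ell(s)\to0$ as $s\to0$, and $\ell(s)\to\infty$ as $s\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $H^j(\cdot,s)$ be the support function of $A_j^{-1}Q_{s\tau_j}$, so that $\partial_sH^j(A_j\xi,s)=\tau_jH_\tau(\xi,s\tau_j)$. Let $\Gamma\subset G_s$ be compact. There is $s'>s$ with $h_{P_{s'}}>h_{P_s}$ on $\Gamma$. By concavity in $s$ and \eqref{conc}, $\partial_sH^j(\cdot,s)\approx1$ on $\Gamma$ for large $j$. Let $\varphi\geq0$ be continuous and supported in $\Gamma$, and extend it with degree one. The transformation rule for area measures gives
\[
\begin{split}
\int\varphi\,dS_{A_j^{-1}Q_{s\tau_j}}&=\frac1{\det A_j}\int\varphi(A_j\xi)\,H_\tau(\xi,s\tau_j)^{-1/\alpha}d\sigma\\
&\approx\frac{\tau_j^{1/\alpha}a_1(\tau_j)^{1-1/\alpha}}{\det A_j}\int\varphi(\hat A_j\xi)\,|\hat A_j\xi|^{-1/\alpha}d\sigma .
\end{split}
\]
The factor in front is $\approx1$ by \eqref{vol}. The last integrands are bounded by $C|\hat A_j\xi|^{1-1/\alpha}$. They are uniformly integrable, because $\hat A_j$ has the eigenvalue $1$ and $1-1/\alpha>-1$. So the last integral tends to $\int\varphi(\pi\xi)|\pi\xi|^{-1/\alpha}d\sigma=c\int_{\Sn\cap E}\varphi\,d\Hm^{m-1}$. The claim follows from the weak continuity of area measures.

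(b) All unit normals of $P_s$ at points of $\partial P_s\cap\inter P_\infty$ lie in $G_s$. By (a), almost every such point has an outer normal in $E$, and by approximation every such point has one. Let $z\in\inter P_\infty\setminus P_s$. A segment from $z$ to an interior point of $P_s$ crosses $\partial P_s$ at such a point. Its normal $\xi\in E$ satisfies $z\cdot\xi>h_{P_s}(\xi)$, so $\pi z\notin L_s$. Taking closures gives the formula for $P_s$. Since $P_s$ is bounded, $\rec P_\infty\cap\ker\pi=\{0\}$, and (F5) applies.

(c) If $\ell(0+)>0$, then $\bigcap_sL_s$ has interior points in $E$, because $\Hm^m(L_s)\approx\ell(s)^m$. By (b), $|P_s|$ is then bounded below as $s\to0$, contrary to \eqref{vol2}. If $\ell$ is bounded, then $P_\infty$ is bounded by (b), which contradicts \eqref{vol2} as $s\to\infty$.
\end{proof}

\subsection{Position of the origin}

\begin{lemma}[Centring]\label{centre}
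There is $c_1>0$ such that every $L\in\mathcal L$ contains the ball of radius $c_1$ about the origin in its linear span.
\end{lemma}

\begin{proof}
By compactness it suffices to show that $0$ is a relative interior point of every $L\in\mathcal L$. Let $\mathcal C(L)$ be the closure of $\bigcup_{s>0}sL$. The quantity
\[
\Hm^m(B_1\cap\mathcal C(L))=\sup_{s>0}\Hm^m(B_1\cap sL)
\]
is lower semicontinuous on $\mathcal L$. Let $L$ be a minimiser, and take a blow-down with $L_1=L$. If the assertion fails, then $\mathcal C:=\mathcal C(L)\neq E$.

\emph{Step 1: $L_\infty=\mathcal C$.} By \eqref{conc}, $\rec L_\infty\subset L_\infty\subset\mathcal C$. By Lemma \ref{blow}(c), any limit $L'\in\mathcal L$ of $L_s/\ell(s)$ as $s\to\infty$ satisfies $\mathcal C(L')\subset\rec L_\infty$. Minimality forces $\mathcal C(L')=\mathcal C$, which proves the claim.

Let $Z$ be the largest linear subspace contained in $\mathcal C$. Applying \eqref{cone} to $\mathcal C\cap Z^\perp$, we find a unit vector $e\perp Z$, interior to $\mathcal C$ in $E$, such that $x\cdot e>0$ on $\mathcal C\setminus Z$.

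\emph{Step 2: for some $\eta>0$,}
\begin{equation}\label{cap}
x+2(\eta-x\cdot e)e\in L\qquad\text{whenever }x\in L,\ x\cdot e\leq\eta .
\end{equation}
Otherwise there are points $x_k\in L$ tending to some $x\in L\cap Z$, and numbers $t_k\to0+$, with $x_k+t_ke\notin L$. Then the line $x+\R e$ misses the interior of $L$ in $E$. Hence $L$ has an outer unit normal $\zeta\in E$ at $x$ with $\zeta\perp e$. If $\zeta\perp Z$, then $h_L(\zeta)=0$, so $\zeta$ is an outer normal of $\mathcal C$ at $0$. This is impossible because $e$ is interior to $\mathcal C$. So $\zeta\cdot\xi_0>0$ for some unit vector $\xi_0\in Z$.

Consider the convex function $v(y)=h_L(y+\xi_0)$ on $E\cap\xi_0^\perp$. Both $\zeta$ and $-e$ are normals of $L$ at $x$, so $v$ is affine on a half-line. We show that this contradicts Lemma \ref{strict}. Put
\[
g(p)=\Hm^{n+1-m}\big(P_\infty\cap\pi^{-1}(p)\big),\qquad p\in\mathcal C .
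\]
By the Brunn-Minkowski inequality, $g^{1/(n+1)}$ is concave. Being nonnegative, it is constant along lines parallel to $\xi_0$. Let $B\subset E\cap\xi_0^\perp$ be a bounded Borel set, and let $B^\sharp\subset\Sn\cap E$ be the set of directions of the vectors $y+\xi_0$, $y\in B$. The points of $L$ with a normal in $B^\sharp$ form a graph of bounded slope over $\partial v(B)$. By Lemma \ref{blow}(b) and Fubini's theorem,
\[
S_{P_1}(B^\sharp)\approx\int_{\partial v(B)}g .
\]
Since $\xi_0\in Z$, Step 1 shows that $h_{P_\infty}(\xi)=\infty$ for all $\xi\in E$ with $\xi\cdot\xi_0>0$. So the closure of $B^\sharp$ lies in $G_1$, and $S_{P_1}(B^\sharp)\approx|B|$ by Lemma \ref{blow}(a). Thus \eqref{wMA} holds and $v$ is strictly convex, a contradiction. This proves \eqref{cap}.

\emph{Step 3: reflection.} By Step 1 and Lemma \ref{blow}(b) there is $\tilde e\in\rec P_\infty$ with $\pi\tilde e=e$. Put $Rz=z+2(\eta-z\cdot e)\tilde e$. By \eqref{cap} and Lemma \ref{blow}(b),
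\begin{equation}\label{cap2}
R\big(P_1\cap\{z\cdot e\leq\eta\}\big)\subset P_1 .
\end{equation}
Let $e_j=A_j\tilde e/|A_j\tilde e|$ and $\eta_j=\eta\,a_1(\tau_j)$, and let $R_j$ be the Euclidean reflection in the hyperplane $\Pi_j=\{x\cdot e_j=\eta_j\}$. Then $e_j\to e$, and
\[
A_j^{-1}R_jA_jz=z+2(\eta-\hat A_jz\cdot e_j)\,\tilde e/|\hat A_j\tilde e|\ \longrightarrow\ Rz .
\]
Fix $z_0\in\inter P_1$ and $\mu>1$. Let $\tilde Q_\tau$, $0\leq\tau\leq\tau_j$, be the solution which at $\tau=\tau_j$ is the dilate of $Q_{\tau_j}$ by the factor $\mu$ about $A_jz_0$. By \eqref{cap2}, for large $j$ the inclusions
\begin{equation}\label{incl}
Q_\tau\subset\inter\tilde Q_\tau,\qquad R_j\big(Q_\tau\cap\{x\cdot e_j\leq\eta_j\}\big)\subset\inter\tilde Q_\tau
\end{equation}
hold at $\tau=\tau_j$. The first persists as $\tau$ decreases, by the avoidance principle. So does the second: a first contact on $\Pi_j$ is excluded by the first inclusion, and a first contact elsewhere by the strong maximum principle.

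Since $0\in Q_\tau$, we obtain $2\eta_je_j=R_j0\in\tilde Q_0$. By scaling,
\[
\tilde Q_0=(1-\mu)A_jz_0+\mu Q_{s\tau_j},\qquad s=1-\mu^{-1-n\alpha}.
\]
Dividing by $a_1(\tau_j)$ and letting $j\to\infty$ gives $2\eta e\in(1-\mu)\pi z_0+\mu L_s$. As $\mu\to1$, the right hand side shrinks to the origin by Lemma \ref{blow}(c). This contradicts $\eta>0$.
\end{proof}

\subsection{The case of $m=n+1$}
Here the conclusion is known \cite{RS}. We give the short argument, which uses the entropy of \cite{AGN,GN}.

Every sequence $\tau_j\to\infty$ is now admissible. By Lemma \ref{centre} and \eqref{vol}, $H\approx a_1\approx\tau^{1/(1+n\alpha)}$ for large $\tau$. Hence $H(\xi,s\tau)\geq2H(\xi,\tau)$ for a fixed large $s$. By concavity, the function $f=\tau H_\tau/H$ satisfies $c\leq f\leq1$ for large $\tau$. With $p=1-1/\alpha$, put
\[
\mathcal E(\tau)=\frac1p\log\Big(\frac1{|\Sn|}\int H^pd\sigma\Big)-\frac1{n+1}\log\frac{|Q_\tau|}{|B_1|},
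\]
where the first term means the average of $\log H$ if $p=0$. Let $\nu$ be the probability measure proportional to $H\,dS_{Q_\tau}$. Then $H^pd\sigma$ is proportional to $f^{1/\alpha}d\nu$, and so
\[
\tau\mathcal E'(\tau)=\frac{\int f^{1+1/\alpha}d\nu}{\int f^{1/\alpha}d\nu}-\int f\,d\nu
=\frac{\iint\big(f(\xi)-f(\zeta)\big)\big(f^{1/\alpha}(\xi)-f^{1/\alpha}(\zeta)\big)d\nu\,d\nu}{2\int f^{1/\alpha}d\nu}\geq0 .
\]
Since $\mathcal E$ is bounded for large $\tau$, there is a sequence $\tau_j\to\infty$ with $\tau_j\mathcal E'(\tau_j)\to0$. As $\nu\approx\sigma$, along a subsequence $f(\cdot,\tau_j)$ tends in $L^1(\sigma)$ to a positive constant, and $Q_{\tau_j}/a_1(\tau_j)$ tends to some $L\in\mathcal L$. Passing to the limit in $dS_{Q_\tau}=(fH/\tau)^{-1/\alpha}d\sigma$ and using (F3), we see that $L$ is a ball centred at the origin.

Thus $\mathcal E(\tau_j)\to0$, while $\mathcal E(0+)=0$ by (F1). So $\mathcal E$ is constant, and $f$ is independent of $\xi$. By (F3), every $Q_\tau$ is a ball centred at the origin.

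\subsection{The case of $m\leq n$}
Put $\kappa=1/(1+(m-1)\alpha)$. Since $(m+1)\alpha>1$, we have
\begin{equation}\label{gap}
2m\kappa>1/\alpha .
\end{equation}

\begin{lemma}[Asymptotics]\label{asym}
There is an $m$-dimensional subspace $E$ with the following property. Write $x=x'+x''$ with $x'\in E$ and $x''\in E^\perp$. For every $\eps>0$ and all sufficiently large $\tau$,
\begin{equation}\label{poly}
H(\xi,\tau)\geq\tau^{\kappa-\eps}|\xi'|\ \text{ on }\Sn,\qquad |x''|\leq\tau^\eps\ \text{ on }Q_\tau .
\end{equation}
\end{lemma}

\begin{proof}
Consider any blow-down. By Lemmas \ref{centre} and \ref{blow}(c), $L_\infty$ is the whole range of $\pi$. By Lemma \ref{blow}(b), $E':=\rec P_\infty$ is then a linear complement of $\ker\pi$, and $P_\infty=E'+F$ with $F=P_1\cap\ker\pi$. Hence $|P_s|\approx\ell(s)^m$, and \eqref{vol2} gives $\ell(s)\approx s^\kappa$. Moreover, for fixed $s$ and large $j$, every point of $A_j^{-1}Q_{s\tau_j}$ differs from a point of $E'$ by a vector in the span of the last $n+1-m$ principal directions of $A_j$. The length of this vector is bounded independently of $s$. So $Q_{s\tau_j}$ lies within distance $Ca_{m+1}(\tau_j)$ of $A_jE'$.

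Arguing by contradiction, we conclude that there is a constant $C_1>1$ with the following property. For every $s>1$ there is $\delta_s>0$ such that, if $\tau\geq1/\delta_s$ and $a_{m+1}(\tau)\leq\delta_sa_1(\tau)$, then
\[
a_{m+1}(s\tau)\leq C_1a_{m+1}(\tau),\qquad C_1^{-1}s^\kappa\leq a_1(s\tau)/a_1(\tau)\leq C_1s^\kappa .
\]
The hypothesis holds for some $\tau$ by the definition of $m$. When $s^\kappa\geq C_1^2$, it passes from $\tau$ to $s\tau$. Iterating with $s$ large, we get for every $\eps>0$
\[
a_{m+1}(\tau)\leq C_\eps\tau^\eps,\qquad C_\eps^{-1}\tau^{\kappa-\eps}\leq a_1(\tau)\leq C_\eps\tau^{\kappa+\eps}\qquad(\tau\geq1).
\]
In particular every sequence $\tau_j\to\infty$ is admissible.

Let $\pi_\tau$ be the orthogonal projection onto a subspace realising $a_{m+1}(\tau)$. By Lemma \ref{centre}, for large $\tau$ the set $\pi_\tau Q_\tau$ contains the ball of radius $c_1a_1/2$ about the origin in this subspace. Hence
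\begin{equation}\label{two}
\tfrac12c_1a_1|\pi_\tau\xi|-a_{m+1}\leq H(\xi,\tau)\leq a_1|\pi_\tau\xi|+a_{m+1}.
\end{equation}
For $\tau\leq\tau'\leq2\tau$, apply \eqref{two} at both times to the unit vectors $\xi\in\ker\pi_{\tau'}$. Since $H(\xi,\tau)\leq H(\xi,\tau')$, we obtain $\|\pi_\tau-\pi_{\tau'}\|\leq C\tau^{2\eps-\kappa}$. So $\pi_\tau$ converges at this rate to the projection onto a subspace $E$, and \eqref{two} becomes
\[
\tfrac12c_1a_1|\xi'|-C\tau^{3\eps}\leq H(\xi,\tau)\leq a_1|\xi'|+C\tau^{3\eps}.
\]
The upper bound gives $|x''|\leq C\tau^{3\eps}$ on $Q_\tau$. As $H\geq c>0$ for $\tau\geq1$, the lower bound gives $a_1|\xi'|\leq C\tau^{3\eps}H$. Since $\eps$ is arbitrary, \eqref{poly} follows.
\end{proof}

By \eqref{poly}, every vector of $E$ is a recession direction of the open convex set $\bigcup_\tau Q_\tau$. Thus the solution fills $E+\omega$, where $\omega=\bigcup_\tau(Q_\tau\cap E^\perp)$.

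We now construct the two barriers. Suppose that a function $\underline H$, with $\underline H_\tau\geq0$ and $\W[\underline H]\geq0$, touches $H$ from below for the first time as $\tau$ decreases. At the contact point $H_\tau\geq\underline H_\tau$ and $\W[H]\geq\W[\underline H]$. So by \eqref{flow} and \eqref{chart},
\begin{equation}\label{touch}
\underline H_\tau^{1/\alpha}\det\W[\underline H]\leq1\qquad\text{and}\qquad\underline v_\tau^{1/\alpha}\det D^2\underline v\leq1
\end{equation}
there, where $\underline v$ represents $\underline H$ in any chart as in \S2.1.

\begin{lemma}[Boundedness]\label{bdd}
The set $\omega$ is bounded. Moreover, there are $\eta,C>0$ such that $(1-C\tau^{-\eta})\,\omega\subset Q_\tau$ for large $\tau$.
\end{lemma}

\begin{proof}
Let $\eps,\eta>0$ be small and let $\Theta$ be large. Choose $r>0$ with $H(\cdot,1)\geq4r$, and put
\[
R=\tfrac14\Theta^{\kappa-\eps},\qquad\delta=\Theta^{-\eta},\qquad\psi(\xi)=\big(R^2|\xi'|^2+r^2|\xi''|^2\big)^{1/2}.
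\]
By \eqref{poly}, $2\psi\leq H(\cdot,\Theta)$. Since $\psi$ is the support function of an ellipsoid, $\det\W[\psi]=R^{2m}r^{2(n+1-m)}\psi^{-n-2}$. Given $z\in Q_{2\Theta}\cap E^\perp$, define
\[
\underline H(\xi,\tau)=(1-\delta)\,z\cdot\xi+\frac{\delta\tau}{2\Theta}\,\psi(\xi),\qquad\Theta\leq\tau\leq2\Theta .
\]
Then $\underline H<H$ at $\tau=2\Theta$. At a contact point we would have $2\psi\leq H=\underline H\leq|z|+\psi$, and so $\psi\leq(2\Theta)^\eps$. There
\[
\underline H_\tau^{1/\alpha}\det\W[\underline H]\geq c\,\delta^{n+1/\alpha}\,\Theta^{-1/\alpha}R^{2m}\psi^{1/\alpha-n-2}\geq c\,\Theta^{2m\kappa-1/\alpha-C(\eps+\eta)},
\]
with $C=C(n)$. By \eqref{gap}, this contradicts \eqref{touch} if $\eps,\eta$ are small and $\Theta$ is large. Hence there is no contact, and
\[
(1-\Theta^{-\eta})\,(Q_{2\Theta}\cap E^\perp)\subset Q_\Theta\cap E^\perp .
\]
The lemma follows by applying this with $\Theta=2^k\tau$, $k=0,1,2,\dots$.
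\end{proof}

\begin{lemma}[Contact]\label{contact}
We have $m\alpha\leq1$.
\end{lemma}

\begin{proof}
Suppose that $m\alpha>1$, so that $\beta:=m+1-1/\alpha>1$. By \eqref{gap} we can choose
\[
\frac1{2m\alpha}<\gamma<\gamma'<\kappa .
\]
Let $z\in E^\perp$ and $r_0$ be the centre and radius of a largest ball of $E^\perp$ contained in $\omega$. Then $B_{r_0}(z)\subset E+\omega$, and $h_\omega(\xi_*)=z\cdot\xi_*+r_0$ for some unit vector $\xi_*\in E^\perp$. For $r_0/2<r<r_0$ define
\[
\underline H(\xi,\tau)=z\cdot\xi+|\xi''|\,\Phi(\rho,\tau),\qquad\Phi=r+q+q^\beta,\qquad q=\tau^\gamma\rho,\qquad\rho=\frac{|\xi'|}{|\xi''|},
\]
on the region $\mathcal R=\{\tau\geq\tau_1,\ \rho\leq\tau^{-\gamma'}\}$. Here $\tau_1$ is large and will be independent of $r$. Note that $q\leq\tau^{\gamma-\gamma'}$ on $\mathcal R$. We claim that $\underline H<H$ on $\mathcal R$.

On the lateral boundary $\rho=\tau^{-\gamma'}$ this follows from \eqref{poly} with $\eps<\kappa-\gamma'$, since $\underline H$ is bounded. It also holds for all sufficiently large $\tau$, because then $Q_\tau\supset B_{(r+r_0)/2}(z)$ and $q+q^\beta<(r_0-r)/2$. So if the claim fails, there is a first contact at a point with $\rho<\tau^{-\gamma'}$. Moreover $\rho>0$ there, since $H$ is smooth while $\underline H$ has a convex corner along $\{\xi'=0\}$.

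Use the chart with $\xi_0=\xi''/|\xi''|$, where $\xi$ is the contact point. At this point $D^2\underline v$ has the eigenvalues
\[
\Phi_{\rho\rho}=\beta(\beta-1)\tau^{2\gamma}q^{\beta-2},\qquad\frac{\Phi_\rho}\rho\geq\frac{\tau^{2\gamma}}q,\qquad\Phi-\rho\Phi_\rho=r-(\beta-1)q^\beta\geq\frac{r_0}4,
\]
with multiplicities $1$, $m-1$ and $n-m$, respectively. Also $\underline v_\tau=\Phi_\tau\geq\gamma q/\tau$. By the choice of $\beta$ the powers of $q$ cancel, and
\[
\underline v_\tau^{1/\alpha}\det D^2\underline v\geq c\,\tau^{2m\gamma-1/\alpha}>1
\]
when $\tau_1$ is large. This contradicts \eqref{touch} and proves the claim.

Taking $\xi=\xi_*$ and letting $r\to r_0$, we obtain
\[
H(\xi_*,\tau_1)\geq h_\omega(\xi_*)=\sup_\tau H(\xi_*,\tau).
\]
This is impossible, because $H_\tau=K^\alpha>0$.
\end{proof}

Since $\alpha>1/2$, Lemma \ref{contact} forces $m=1$ and $\alpha\leq1$. By Lemma \ref{bdd} the solution then fills a cylinder. Together with \S4.3, this proves Theorem \ref{Tc}. Theorems \ref{Tnc} and \ref{Tc} give Theorem \ref{T2}, and all of Theorem \ref{T1} except the uniqueness for type (III).

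\subsection{Uniqueness when $\alpha=1$}
Let the solution fill $\Omega=\omega\times\R$, where now $E=\R e_{n+1}$. By \eqref{flow}, the diffeomorphism $X:\Sn\times(0,\infty)\to\Omega\setminus\{0\}$ has Jacobian $H_\tau\det\W[H]=1$. In particular $|Q_\tau|=|\Sn|\tau$. Put $\lambda=|\Sn|/(2|\omega|)$.

\begin{lemma}\label{oval}
There is a concave function $F$ on $\omega$, depending only on $\omega$, such that after a vertical translation of the solution the sets
\[
O_\tau=\{(x,x_{n+1})\in\Omega:\ |x_{n+1}|\leq F(x)+\lambda\tau\}
\]
satisfy $Q_\tau\subset O_\tau$, and $|O_\tau\setminus Q_\tau|\to0$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Write $\inter Q_\tau=\{-f^-(x,\tau)<x_{n+1}<f^+(x,\tau),\ x\in\omega_\tau\}$. The domains $\omega_\tau$ increase to $\omega$. By \eqref{conc}, $Q_\tau/\tau$ decreases to a segment $[-\lambda_-,\lambda_+]e_{n+1}$. By concavity, $H_\tau$ decreases to $\lambda_\pm|\xi_{n+1}|$ on $\{\pm\xi_{n+1}>0\}$. Letting $\tau\to\infty$ in
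\[
|\omega_\tau|=\int_{\{\pm\xi_{n+1}>0\}}\frac{|\xi_{n+1}|}{H_\tau}\,d\sigma
\]
shows that $\lambda_\pm=\lambda$. Hence $f^\pm_\tau\geq\lambda$, and $f^\pm-\lambda\tau$ increase to concave functions $F^\pm:\omega\to(-\infty,\infty]$.

We next estimate $\delta(\tau)=|\omega\setminus\omega_\tau|$. Suppose that $X=X(\xi,\tau')$, with $\tau\leq\tau'\leq2\tau$ and $|X_{n+1}|\leq\lambda\tau/4$. By Lemma \ref{bdd},
\[
\begin{split}
h_\omega(\xi'')+\tfrac14\lambda\tau|\xi_{n+1}|\geq X\cdot\xi&\geq H(\xi,\tau/2)+\tfrac12\lambda\tau|\xi_{n+1}|\\
&\geq h_\omega(\xi'')-C\tau^{-\eta}+\tfrac12\lambda\tau|\xi_{n+1}| .
\end{split}
\]
So $|\xi_{n+1}|\leq C\tau^{-1-\eta}$, and the set of such points $X$ has volume at most $C\tau^{-\eta}$. Summing over the times $2^k\tau$, we see that $(\Omega\setminus Q_\tau)\cap\{|x_{n+1}|\leq\lambda\tau/4\}$ has volume at most $C\tau^{-\eta}$. Therefore $\delta(\tau)\leq C\tau^{-1-\eta}$.

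The function $g=f^++f^--2\lambda\tau$ satisfies
\[
g_\tau\geq0,\qquad\int_{\omega_\tau}g=2\lambda\tau\delta(\tau),\qquad\int_{\omega_\tau}g_\tau=2\lambda\delta(\tau).
\]
Hence
\[
0\leq\int_{\omega_\tau}(F^++F^-)\leq2\lambda\tau\delta(\tau)+2\lambda\int_\tau^\infty\delta\leq C\tau^{-\eta}.
\]
It follows that $F^\pm$ are finite, hence bounded above, and that they are integrable with $\int_\omega(F^++F^-)=0$. After a vertical translation both have integral zero.

By \eqref{chart} with $\xi_0=\pm e_{n+1}$, the map $-Df^\pm$ pushes the Lebesgue measure on $\omega_\tau$ onto $v_\tau^{-1}(1+|y|^2)^{-(n+1)/2}dy$, where $v_\tau$ decreases to $\lambda$. The gradients converge almost everywhere. So both $-DF^+$ and $-DF^-$ push the Lebesgue measure on $\omega$ onto $\lambda^{-1}(1+|y|^2)^{-(n+1)/2}dy$. By (F4), $F^+=F^-=:F$, and $F$ depends only on $\omega$. Finally, $Q_\tau\subset O_\tau$ by monotonicity, and
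\[
|O_\tau|\leq2\lambda\tau|\omega|+2\int_{\omega_\tau}F+C\delta(\tau)\leq|Q_\tau|+C\tau^{-\eta}. \qedhere
\]
\end{proof}

Now let $Q_\tau$ and $Q'_\tau$ be two compact solutions which fill $\Omega$ and become extinct at $\tau=0$. Translate each of them vertically as in Lemma \ref{oval}. Then
\begin{equation}\label{zero}
|Q_\tau\setminus Q'_\tau|\leq|O_\tau\setminus Q'_\tau|\to0\qquad\text{as }\tau\to\infty .
\end{equation}
Consider a point which enters the increasing family $Q_\tau\cap Q'_\tau$ at time $\tau$. Either it has the form $X(\xi,\tau)\in Q'_\tau$, and then $H(\xi,\tau)\leq H'(\xi,\tau)$; or it has the form $X'(\xi,\tau)\in\inter Q_\tau$, and then $H'(\xi,\tau)<H(\xi,\tau)$. These two sets of parameters $(\xi,\tau)$ are disjoint, and both $X$ and $X'$ preserve measure. So $|Q_\tau\cap Q'_\tau|$ grows at a rate of at most $|\Sn|$, and
\[
|Q_\tau\setminus Q'_\tau|=|\Sn|\tau-|Q_\tau\cap Q'_\tau|
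\]
is nondecreasing in $\tau$. By \eqref{zero} it vanishes identically. As the two bodies have equal volume, $Q_\tau=Q'_\tau$ for all $\tau$. This completes the proof of Theorem \ref{T1}.

\begin{thebibliography}{99}

\bibitem{A99} B. Andrews, \emph{Gauss curvature flow: the fate of the rolling stones}, Invent. Math. \textbf{138} (1999), 151--161.

\bibitem{A00} B. Andrews, \emph{Motion of hypersurfaces by Gauss curvature}, Pacific J. Math. \textbf{195} (2000), 1--34.

\bibitem{AGN} B. Andrews, P. Guan and L. Ni, \emph{Flow by powers of the Gauss curvature}, Adv. Math. \textbf{299} (2016), 174--201.

\bibitem{BCN} T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei and V.-M. Wheeler, \emph{Ancient solutions for flow by powers of the curvature in $\R^2$}, Calc. Var. Partial Differential Equations \textbf{61} (2022).

\bibitem{BL} T. Bourni and M. Langford, \emph{Differential Harnack inequalities via concavity of the arrival time}, Comm. Anal. Geom. \textbf{31} (2023).

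\bibitem{BLT} T. Bourni, M. Langford and G. Tinaglia, \emph{Convex ancient solutions to curve shortening flow}, Calc. Var. Partial Differential Equations \textbf{59} (2020).

\bibitem{BCD} S. Brendle, K. Choi and P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. \textbf{219} (2017), 1--16.

\bibitem{Ca1} L. A. Caffarelli, \emph{A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity}, Ann. of Math. \textbf{131} (1990), 129--134.

\bibitem{Ca2} L. A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation}, Ann. of Math. \textbf{131} (1990), 135--150.

\bibitem{CCD} B. Choi, K. Choi and P. Daskalopoulos, \emph{Uniqueness of ancient solutions to Gauss curvature flow asymptotic to a cylinder}, J. Differential Geom. \textbf{127} (2024), 77--104.

\bibitem{CDL} K. Choi, P. Daskalopoulos and K.-A. Lee, \emph{Translating solutions to the Gauss curvature flow with flat sides}, Anal. PDE \textbf{14} (2021), 595--616.

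\bibitem{CW} K.-S. Chou and X.-J. Wang, \emph{Minkowski problem for complete noncompact convex hypersurfaces}, Topol. Methods Nonlinear Anal. \textbf{6} (1995), 151--162.

\bibitem{Ch85} B. Chow, \emph{Deforming convex hypersurfaces by the $n$th root of the Gaussian curvature}, J. Differential Geom. \textbf{22} (1985), 117--138.

\bibitem{Ch91} B. Chow, \emph{On Harnack's inequality and entropy for the Gaussian curvature flow}, Comm. Pure Appl. Math. \textbf{44} (1991), 469--483.

\bibitem{CG} B. Chow and R. Gulliver, \emph{Aleksandrov reflection and geometric evolution of hypersurfaces}, Comm. Anal. Geom. \textbf{9} (2001), 261--280.

\bibitem{DHS} P. Daskalopoulos, R. Hamilton and N. \v{S}e\v{s}um, \emph{Classification of compact ancient solutions to the curve shortening flow}, J. Differential Geom. \textbf{84} (2010), 455--464.

\bibitem{GN} P. Guan and L. Ni, \emph{Entropy and a convergence theorem for Gauss curvature flow in high dimension}, J. Eur. Math. Soc. \textbf{19} (2017), 3735--3761.

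\bibitem{Ha} R. Hamilton, \emph{Worn stones with flat sides}, in: A tribute to Ilya Bakelman, Discourses Math. Appl. \textbf{3}, Texas A\&M Univ., 1994, 69--78.

\bibitem{HL} Y. Huang and J. Liu, \emph{Noncompact $L_p$-Minkowski problems}, Indiana Univ. Math. J. \textbf{70} (2021), 855--880.

\bibitem{JS} Y. Jhaveri and O. Savin, \emph{On the regularity of optimal transports between degenerate densities}, Arch. Ration. Mech. Anal. \textbf{245} (2022), 819--861.

\bibitem{Mc} R. J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. \textbf{80} (1995), 309--323.

\bibitem{RS} S. Risa and C. Sinestrari, \emph{Ancient solutions of geometric flows with curvature pinching}, J. Geom. Anal. \textbf{29} (2019), 1206--1232.

\bibitem{Ro} R. T. Rockafellar, \emph{Convex analysis}, Princeton Univ. Press, 1970.

\bibitem{S} R. Schneider, \emph{Convex bodies: the Brunn-Minkowski theory}, 2nd ed., Cambridge Univ. Press, 2014.

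\bibitem{Ts} K. Tso, \emph{Deforming a hypersurface by its Gauss-Kronecker curvature}, Comm. Pure Appl. Math. \textbf{38} (1985), 867--882.

\bibitem{U} J. Urbas, \emph{Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers}, Math. Ann. \textbf{311} (1998), 251--274.

\bibitem{W} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. \textbf{173} (2011), 1185--1239.

\end{thebibliography}

\end{document}
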